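# Hessian minors, Hölder continuity and Alexandrov's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fu proved that a limit of smooth functions whose Hessian minors are all bounded in $L^1$ is locally bounded and twice differentiable almost everywhere. We show that the principal minors of order at most $\lfloor n/2\rfloor+1$ suffice, and that this order is optimal for $n\ge3$. Bounds on all principal minors give locally uniform convergence and Hölder continuity with the optimal exponent $2/(n+1)$. We also prove Fu's conjecture on the regularity of all Monge–Ampère functions in dimension three. Finally, we show that in dimension at least four there are Monge–Ampère functions that are not strongly approximable.

## 1. Introduction

Throughout, $n\ge2$, $U\subset\mathbb R^n$ is open, and $Q_r=(-r,r)^n$. For $I\subset\{1,\dots,n\}$, write
$$M_Iu=\det(\partial_i\partial_ju)_{i,j\in I},\qquad M_\emptyset u=1.$$
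A function is *twice differentiable* at $x$ if it differs from a quadratic polynomial by $o(|y-x|^2)$ as $y\to x$.

### Known results

Alexandrov proved that convex functions are twice differentiable a.e. The same holds for $W^{2,p}$ functions with $p>n/2$ (Calderón–Zygmund [CZ]) and for $k$-convex functions with $k>n/2$ (Chaudhuri–Trudinger [CT]).

Call $f$ *strongly approximable* if it is the $L^1_{\rm loc}$ limit of functions $f_j\in C^2(U)$ for which all Hessian minors of all orders are bounded in $L^1_{\rm loc}$. Fu's theorem [F2] states that then:

- the $f_j$ are locally uniformly bounded;
- $f_j\to f$ a.e.;
- $\limsup f_j$ and $\liminf f_j$ are twice differentiable a.e.

Pokorný and Rataj [PR] later showed that differences of convex functions are strongly approximable.

A function $f\in W^{1,1}_{\rm loc}(U)$ is *Monge–Ampère* (Fu [F1], Jerrard [J]) if there is an integer rectifiable $n$-current $T$ in $U\times\mathbb R^n$, with coordinates $(x,p)$, such that:

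1. $\partial T=0$;
2. $T$ annihilates all multiples of $\omega=\sum dx_i\wedge dp_i$;
3. the measure $\nu(K):=\|T\|(K\times\mathbb R^n)$ is finite on compact sets $K\subset U$;
4. $T(\phi\,dx_1\wedge\dots\wedge dx_n)=\int\phi(x,\nabla f(x))\,dx$ for all test functions $\phi$.

Strongly approximable functions are Monge–Ampère. In [F2], Fu conjectured that his theorem applies to all Monge–Ampère functions, and suggested that they might all be strongly approximable. He noted that for $n>2$ even their continuity and local boundedness were unknown. I know of no later answer to these questions, and of no continuity theorem for general strongly approximable functions when $n\ge3$.

### New results

For $f_j\in C^2(U)$ converging to $f$ in $L^1_{\rm loc}$, consider the hypothesis
$$\sup_j\int_K|M_If_j|<\infty\quad\text{for all compact }K\subset U\text{ and all }1\le|I|\le k.\tag{$H_k$}$$
Fu's hypothesis implies $(H_n)$.

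**Theorem A.** *Assume $(H_k)$ for some $k$ with $n/2<k\le n$. Then the $f_j$ are locally uniformly bounded. Along any subsequence for which the measures $\sum_{1\le|I|\le k}|M_If_j|\,dx$ converge weakly, $f_j\to f$ a.e., and $\limsup f_j$ and $\liminf f_j$ are twice differentiable a.e.*

*If instead $n\ge3$ and $k\le n/2$, then $f$ can be essentially unbounded on every open set.*

Fu's proof makes the same passage to a subsequence. Under $(H_n)$ it is unnecessary, by the next theorem.

**Theorem B.** *Every $u\in C^2(\overline Q_4)$ satisfies*
$$\|u\|_{C^{0,2/(n+1)}(Q_1)}\le C_n\Big(\|u\|_{L^1(Q_4)}+\sum_{I\ne\emptyset}\|M_Iu\|_{L^1(Q_4)}^{1/|I|}\Big).$$
*Hence, under $(H_n)$, the whole sequence converges locally uniformly and $f\in C^{0,2/(n+1)}_{\rm loc}(U)$. No modulus of continuity $o(\delta^{2/(n+1)})$ is valid for all strongly approximable functions.*

**Theorem C.** *Every Monge–Ampère function on an open subset of $\mathbb R^3$ has a representative that is locally $C^{0,1/2}$ and twice differentiable a.e. The exponent is optimal.*

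**Theorem D.** *For every $n\ge4$ there is a Lipschitz Monge–Ampère function on $\mathbb R^n$ that has no approximating sequence satisfying $(H_n)$. In particular, it is not strongly approximable.*

Fu's regularity conjecture for general Monge–Ampère functions is not settled here when $n\ge4$. Theorem D shows that it cannot be proved by strong approximation.

## 2. Proof of Theorem A

We use the Alexandrov maximum principle [GT, Lemma 9.2]. If $R\subset\mathbb R^d$ is a closed box and $v\in C^2(R)$, then
$$\max_R|v|\le\max_{\partial R}|v|+C_d\operatorname{diam}(R)\Big(\int_R|\det D^2v|\Big)^{1/d}.\tag{1}$$
Fu applies (1) to the faces of a box, in all dimensions up to $n$. We stop at dimension $k$ and finish with an iteration of De Giorgi type on the projections of superlevel sets.

**Proposition 1.** *If $n/2<k\le n$ and $u\in C^2(\overline Q_2)$, then*
$$\sup_{Q_1}|u|\le C_n\Big(\|u\|_{L^1(Q_2)}+\sum_{1\le|I|\le k}\|M_Iu\|_{L^1(Q_2)}^{1/|I|}\Big).$$

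*Proof.* By homogeneity, assume that the bracket is at most $1$. Let $\pi_I$ be the projection that deletes the coordinates in $I$. Set
$$E(t,\rho)=\{x\in Q_\rho:|u(x)|>t\},\qquad a_d(t,\rho)=\max_{|I|=d}|\pi_IE(t,\rho)|.$$
These sets are open. On $\mathbb R^0$ we use counting measure.

**Step 1: a recursive inequality.** Fix $I$ with $1\le|I|=d\le k$, and let $\eta>0$ and $0<r<\rho\le2$. Write $E=E(t,\rho)$. For $y\in\mathbb R^{n-d}$ and $i\in I$, put
$$B_i(y)=\{x_i:x\in E,\ \pi_Ix=y\},\qquad F_i=\{y:|B_i(y)|>r/2\}.$$
The set $F_i$ is open, by Fatou's lemma.

Suppose that $x\in E(t+\eta,\rho-r)$ and that $y=\pi_Ix$ belongs to none of the $F_i$. For each $i\in I$, choose points of $(x_i-r,x_i)$ and $(x_i,x_i+r)$ outside $B_i(y)$. They determine a $d$-dimensional box $R\subset Q_\rho\cap\pi_I^{-1}(y)$ containing $x$, with $|u|\le t$ on $\partial R$. By (1), $\int_R|M_Iu|\ge c(\eta/r)^d$. Fubini's theorem now gives
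$$|\pi_IE(t+\eta,\rho-r)|\le\sum_{i\in I}|F_i|+C(r/\eta)^d.\tag{2}$$

We bound $|F_i|$ in two ways. The sets $B_i(y)$ are the sections of $\pi_{I\setminus\{i\}}E$, so
$$|F_i|\le2a_{d-1}(t,\rho)/r.\tag{3}$$

Next let $j\notin I$ and $I'=(I\setminus\{i\})\cup\{j\}$. Over each point of the projection of $F_i$ along the $j$th axis, the section of $\pi_{I'}E$ has length greater than $r/2$. That projection therefore has measure at most $2a_d(t,\rho)/r$. With $l=n-d$, the Loomis–Whitney inequality gives
$$|F_i|\le\big(2a_d(t,\rho)/r\big)^{l/(l-1)}\qquad\text{if }l\ge2.\tag{4}$$
If $l=1$, the same projection bound shows that $F_i$ is empty whenever $2a_d(t,\rho)<r$.

**Step 2: starting the iteration.** For $\tau\ge1$ we have $a_0(\tau,2)\le1/\tau$. Apply (2) and (3) for $d=1,\dots,k$, with $\eta=\tau$ and $r=1/(2n)$. This yields
$$a_k((k+1)\tau,3/2)\le C/\tau.\tag{5}$$
If $k=n$ we are done, since $a_n<1$ means that the set is empty.

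**Step 3: iterating.** Otherwise $1\le l=n-k<k$. Choose $\theta\in(1/k,1/l)$, and then $\gamma>0$ with $(\theta-\gamma)k>1$. If $l\ge2$, we also have $(1-\theta)l/(l-1)>1$.

Apply (2) and (4), or its substitute for $l=1$, with $d=k$, $r=a^\theta$ and $\eta=a^\gamma$. We find $a_*=a_*(n)>0$ such that, for $0<a\le a_*$ and $1\le\rho\le2$,
$$a_k(t,\rho)\le a\quad\Longrightarrow\quad a_k(t+a^\gamma,\rho-a^\theta)\le a/2.$$
Decrease $a_*$ so that $\sum_{i\ge0}(2^{-i}a_*)^\theta\le1/2$ and $\sum_{i\ge0}(2^{-i}a_*)^\gamma\le1$. Choose $\tau$ in (5) with $C/\tau\le a_*$. Iteration gives $a_k((k+1)\tau+1,1)=0$. An open set with a null projection is empty, so $|u|\le(k+1)\tau+1$ on $Q_1$. ∎

**Lemma 2.** *Suppose that $f\in L^1_{\rm loc}(U)$ and that $\Delta f$ is a Radon measure. For a.e. $x_0$ there is a quadratic polynomial $P$ such that*
$$\int_{x_0+Q_R}\big(|f-P|+R|\nabla f-\nabla P|\big)=o(R^{n+2}).$$

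*Proof.* Locally, $\nabla f$ is a smooth field plus the convolution of a finite measure with a multiple of $x/|x|^n$. By [ABC, Theorem 3.4], the convolution of a finite measure with a kernel that is $C^2$ away from $0$ and homogeneous of degree $1-n$ is differentiable a.e. in the $L^1$ sense.

Thus at a.e. Lebesgue point $x_0$ of $f$ there is an affine map $L$ with $\int_{x_0+Q_R}|\nabla f-L|=o(R^{n+1})$. The linear part of $L$ is an $L^1$ limit of gradients, so it is symmetric. Hence $L=\nabla P$ for a quadratic $P$ with $P(x_0)=f(x_0)$. Summing the Poincaré inequality for $f-P$ over the cubes $x_0+Q_{2^{-i}R}$ gives the remaining bound. ∎

*Proof of Theorem A.* Local uniform boundedness follows from Proposition 1. The passage to differentiability follows Fu's scheme.

Let $\mu$ be the weak limit of the measures in the statement. By $(H_1)$, $\Delta f$ is a measure. Almost every point, which we translate to $0$, satisfies the conclusion of Lemma 2 and also
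$$|\mu-\lambda\,dx|(Q_R)=o(R^n)$$
for some constant $\lambda\ge0$.

Fix $0<\varepsilon<1/2$. Let $y\in\overline Q_R$ and $\rho=\varepsilon R$, and let $\ell$ be the affine function tangent to $P$ at $y$. Apply Proposition 1, rescaled to $y+Q_{2\rho}$, to $f_j-\ell$. We obtain
$$\limsup_j|f_j(y)-P(y)|\le C\rho^{-n}\int_{y+Q_{2\rho}}|f-\ell|+C\rho^2\sum_{d=1}^k\big(\rho^{-n}\mu(y+\overline Q_{2\rho})\big)^{1/d}.$$
For all sufficiently small $R$, the right side is at most $C(n,P,\lambda)\varepsilon^2R^2$, uniformly in $y$. Therefore $f_j(0)\to P(0)=f(0)$, and both $\limsup f_j$ and $\liminf f_j$ equal $P(y)+o(|y|^2)$.

For sharpness, let $n\ge3$, and let $w\ge0$ be $\log\log(1/|x|)$ cut off near $0$. Then $w\in W^{2,n/2}$. For a dense sequence $(x_i)$, the function $f=\sum2^{-i}w(\cdot-x_i)$ belongs to $W^{2,n/2}$ and is essentially unbounded on every open set. By Hölder's inequality, its mollifications satisfy $(H_k)$ for $k\le n/2$. ∎

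## 3. Proof of Theorem B

The proof uses a generating function and a linking argument of the kind in [BR]. It is motivated by Viterbo's principle that a Lagrangian of small volume can be displaced with small energy [V].

**Proposition 3.** *Let $u\in C^2(\overline Q_1)$ satisfy $|u|\le1$ and $\int_{Q_1}|M_Iu|\le1$ for all $I\ne\emptyset$. Then*
$$u(\delta e_n)-u(0)\le C_n\delta^{2/(n+1)}\qquad\text{for }0<\delta<2^{-n-1}.$$

*Proof.* Put $m=n-1$ and write $x=(y,s)\in\mathbb R^m\times\mathbb R$. Set
$$r=\delta^{1/(n+1)}<\tfrac12,\qquad L=Ar^{-m},$$
where $A\ge4$ is a dimensional constant to be chosen.

**Step 1: choosing a grid.** Choose $\alpha,\beta\in(0,r)^m$, $\sigma\in(1/2,1)$ and $c\in(L,2L)$ independently and uniformly. Define
$$Z=\{(y,s)\in Q_1:\text{ for every }i\le m,\ \ |y_i|=\alpha_i\ \text{ or }\ \partial_iu(y,s)\in\beta_i+r\mathbb Z\}.$$
We claim that, with positive probability,

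- **(a)** $\partial_su\ne c$ on $Z$;
- **(b)** $|y\cdot\nabla_yu+cs|>2n$ on $Z\cap\{|s|=\sigma\}$.

For $I\subset\{1,\dots,m\}$, let $Z_I$ be the set where $\partial_iu\in\beta_i+r\mathbb Z$ for $i\in I$ and $|y_i|=\alpha_i$ for $i\notin I$. Then $Z=\bigcup_IZ_I$. The maps
$$\big((\partial_iu)_{i\in I},(y_i)_{i\notin I},\partial_su\big)\qquad\text{and}\qquad\big((\partial_iu)_{i\in I},(y_i)_{i\notin I},s\big)$$
have absolute Jacobians $|M_{I\cup\{n\}}u|$ and $|M_Iu|$. The area formula therefore gives
$$\mathbb E\,\#\big(Z_I\cap\{\partial_su=c\}\big)\le\frac1{r^mL}=\frac1A,\qquad\mathbb E\,\#\big(Z_I\cap\{|s|=\sigma\}\big)\le Cr^{-m}.$$

The first bound shows that (a) fails with probability at most $2^m/A$. For fixed $\alpha,\beta,\sigma$, each point of $Z\cap\{|s|=\sigma\}$ violates (b) only when $c$ lies in an interval of length at most $8n$. So (b) fails with probability at most $Cr^{-m}/L=C/A$. Taking $A$ large proves the claim. Fix parameters satisfying (a) and (b).

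**Step 2: a function without critical points in a range of levels.** Multiply $u$ by a cutoff in $y$ that takes values in $[0,1]$, equals $1$ on $[-1/2,1/2]^m$, and is supported in $(-1,1)^m$. We keep the name $u$. We will use (a) and (b) only where $|y|_\infty\le r$, and there nothing has changed.

Let $H_i$ be a mollification at scale $\varepsilon$ of the sawtooth function
$$t\mapsto\alpha_i\operatorname{dist}(t,\beta_i+2r\mathbb Z),$$
and put $H(\xi)=\sum_iH_i(\xi_i)$. Then $0\le H\le mr^2$ and $|H_i'|\le\alpha_i$. Moreover, $|H_i'|=\alpha_i$ outside the $\varepsilon$-neighbourhood of $\beta_i+r\mathbb Z$.

On $W=\mathbb R^m\times\mathbb R^m\times[-\sigma,\sigma]$, define
$$\Phi(y,\xi,s)=u(y,s)-cs-\xi\cdot y+H(\xi),\qquad X=\big(\nabla_y\Phi,\nabla_\xi\Phi,(\sigma^2-s^2)\partial_s\Phi\big).$$
The vector field $X$ is $C^1$, has at most linear growth, and is tangent to $\partial W$. It therefore has a complete flow. Also,
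$$X\Phi=|\nabla_yu-\xi|^2+|\nabla H(\xi)-y|^2+(\sigma^2-s^2)(\partial_su-c)^2.$$

We claim that for small $\varepsilon$, the function $X\Phi$ has no zero in $\{|\Phi|\le n\}$. At such a zero we have $\xi=\nabla_yu$ and $y=\nabla H(\xi)$. In addition, either $\partial_su=c$, or else $|s|=\sigma$ and
$$|y\cdot\nabla_yu+cs|=|u+H-\Phi|\le1+m+n=2n.$$
If such zeros existed for a sequence $\varepsilon\to0$, the points $(y,s)$ would accumulate at a point of $Z$ violating (a) or (b). This proves the claim.

Fix such an $\varepsilon$. Since $X\Phi\to\infty$ at infinity, there is $\kappa>0$ with
$$X\Phi\ge\kappa\quad\text{on }\{|\Phi|\le n\}.\tag{6}$$

**Step 3: linking.** Let $V(y,s)=\int_0^1\nabla_yu(ty,s)\,dt$, so that $u(y,s)-u(0,s)=y\cdot V(y,s)$. The formulas
$$y=a+b,\qquad\xi=V(y,s)-a+b$$
define global continuous coordinates $(a,b,s)$ on $W$. In these coordinates,
$$\Phi=u(0,s)-cs+|a|^2-|b|^2+H(\xi).$$
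Consider
$$D=\{a=0,\ |b|\le2,\ 0\le s\le\sigma\},\qquad\Gamma=\{b=0,\ s=\delta\}.$$
Since $|u|\le1$ and $c\sigma\ge2$, we have
$$\max_D\Phi\le n,\qquad\max_{\partial D}\Phi\le u(0,0)+mr^2,\qquad\inf_\Gamma\Phi\ge u(0,\delta)-c\delta.$$

Suppose that $u(0,\delta)-c\delta>u(0,0)+mr^2$. Let $\varphi_t$ be the flow of $-X$. It does not increase $\Phi$, so $\varphi_t(\partial D)$ misses $\Gamma$ for every $t\ge0$. By homotopy invariance, the map
$$(b,s-\delta)\circ\varphi_t:D\to\mathbb R^{m+1}$$
has degree $1$ at $0$. Hence $\varphi_t(D)$ meets $\Gamma$ for every $t\ge0$. However, (6) implies that $\Phi<-n$ on $\varphi_t(D)$ for large $t$, whereas $\Phi>-1$ on $\Gamma$. This is a contradiction.

Since $\delta=r^{m+2}$, we conclude that
$$u(0,\delta)-u(0,0)\le c\delta+mr^2\le(2A+m)r^2.\qquad∎$$

*Proof of Theorem B.* Proposition 1, rescaled, bounds $\sup_{Q_2}|u|$ by the right side of the asserted estimate. Normalize $u$ and apply Proposition 3 to $\pm u$, at each point of $Q_1$ and in each coordinate direction. This proves the estimate. The convergence statement follows from the Arzelà–Ascoli theorem.

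For sharpness, take $\phi\in C_c^\infty(Q_1)$ with $\phi(0)=1$. For $0<r<1$, put
$$u_r(y,s)=r^2\phi(y/r,s/r^{n+1}).$$
Then $D^2u_r=\Lambda(D^2\phi)\Lambda$, where $\Lambda=\operatorname{diag}(1,\dots,1,r^{-n})$. Every minor is $O(r^{-2n})$, and the support has volume $O(r^{2n})$. So all minors are bounded in $L^1$ independently of $r$. On the other hand,
$$u_r(0)-u_r(r^{n+1}e_n)=r^2.$$

Given a modulus $\varpi(\delta)=o(\delta^{2/(n+1)})$, choose summable $r_i$ with $2^{-i}r_i^2\ge i\,\varpi(r_i^{n+1})$. Sum translates of $2^{-i}u_{r_i}$ whose supporting boxes are disjoint and lie in a bounded set. The partial sums form a strong approximation. The limit admits no multiple of $\varpi$ as a modulus of continuity. ∎

## 4. Proof of Theorem C

Let $n=3$, and let $f,T,\nu$ be as in the definition. We work directly with the current. Our first goal is the following estimate, for $\overline Q_4\subset U$:
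$$\|f\|_{W^{1,1}(Q_4)}+\nu(Q_4)\le A\quad\Longrightarrow\quad\|f\|_{C^{0,1/2}(Q_1)}\le C(A).\tag{7}$$
In this section, subscripts on the scalar functions $\phi,\psi,\chi,\zeta$ denote partial derivatives.

**Step 1: $f\in L^\infty_{\rm loc}$ and $\nabla f\in L^2_{\rm loc}$.** Let $G(p)$ be smooth with bounded gradient, and let $\phi\in C_c^\infty(U)$. Applying $\partial T=0$ to $\phi\,G\,{*dx_j}$, where $*$ is the Hodge star of $\mathbb R^3$, gives
$$\int G(\nabla f)\,\phi_j\,dx=-T(\phi\,dG\wedge*dx_j).\tag{8}$$
To justify this, insert a cutoff in $p$ at scale $R$. The extra term is a uniformly bounded form supported in $\{|p|\ge R\}$, so it tends to zero by property 3. Taking $G=p_i$ shows that $D^2f$ is a measure with $|D^2f|\le C\nu$.

Now take $G=G(p_1)=\sqrt{1+p_1^2}$. Use successively (8), property 2, and $T\big(d(\phi\,G'\,dp_2\wedge dx_3)\big)=0$. This gives
$$\begin{aligned}
\int G(\partial_1f)\,\phi_{22}\,dx&=-T(\phi_2G'\,dx_1\wedge dp_1\wedge dx_3)\\
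&=T(\phi_2G'\,dx_2\wedge dp_2\wedge dx_3)\\
&=-T\big((\phi_1G'\,dx_1+\phi\,G''\,dp_1)\wedge dp_2\wedge dx_3\big).
\end{aligned}$$
The indices $2$ and $3$ can be exchanged. Therefore
$$\Big|\int G(\partial_1f)\,\phi_{jj}\,dx\Big|\le\int(|\phi|+|\phi_1|)\,d\nu\qquad(j=2,3).\tag{9}$$

Choose $0\le\chi\in C_c^\infty(Q_4)$ equal to $1$ on $Q_3$, and put
$$g(x_2,x_3)=\int\chi\,G(\partial_1f)\,dx_1.$$
For a test function $\zeta(x_2,x_3)$ we have
$$\chi\zeta_{jj}=(\chi\zeta)_{jj}-2(\chi_j\zeta)_j+\chi_{jj}\zeta.$$
By (8) and (9), it follows that $|\int g\,\zeta_{jj}|\le C(A)\|\zeta\|_\infty$. Thus $(\partial_2+\partial_3)(\partial_2-\partial_3)g$ is a measure of mass at most $C(A)$. Since $g$ has compact support, its value at almost every point is a fixed multiple of the measure of a rotated quadrant. Hence $g\le C(A)$ a.e.

So $f$ has variation at most $C(A)$ on almost every segment in $Q_3$ parallel to $e_1$. The same holds for $e_2$ and $e_3$. Joining almost every pair of points by three such segments gives $\|f\|_{L^\infty(Q_3)}\le C(A)$.

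Finally, apply the identity
$$\int\phi|\nabla v|^2=-\int\phi\,v\Delta v+\tfrac12\int v^2\Delta\phi$$
to mollifications of $f$, with a cutoff $\phi$ supported in $Q_3$. We obtain
$$\int_{Q_2}|\nabla f|^2\le C(A).\tag{10}$$
By translation and scaling, $\nabla f\in L^2_{\rm loc}(U)$.

**Step 2: the minors of order two.** We prove that for $\psi\in C_c^\infty(U)$,
$$\int q(x,\nabla f)\,dx=-2\,T(\psi\,dp_1\wedge dp_2\wedge dx_3),\qquad q=\psi_{22}p_1^2-2\psi_{12}p_1p_2+\psi_{11}p_2^2.\tag{11}$$
For smooth functions this is the familiar very weak form of the Hessian determinant; see [I]. For general $T$, a cutoff argument does not suffice, because the forms involved grow quadratically in $p$. We use integrality instead.

Define
$$\alpha=\psi\,(p_1dp_2-p_2dp_1)+(\psi_1p_2-\psi_2p_1)(p_1dx_1+p_2dx_2).$$
On each hyperplane $\{x_3=s\}$, direct differentiation gives
$$d\alpha=2\psi\,dp_1\wedge dp_2+q\,dx_1\wedge dx_2-2(\psi_1p_2-\psi_2p_1)\,\omega.$$

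We use the slicing theory of [Fe, 4.2.1 and 4.3]. For a.e. $s$, the slice $T_s$ of $T$ by $x_3=s$ is an integer rectifiable cycle with finite mass over compact subsets of $U$. It annihilates multiples of $\omega$ and satisfies the two-dimensional version of property 4. We may also assume that $\nabla f(\cdot,s)\in L^2_{\rm loc}$. Fix such an $s$.

For a.e. $R$, the current $S_R=\partial(T_s\llcorner\{|p|<R\})$ is an integer rectifiable $1$-cycle supported in $\{|p|=R\}$, and
$$S_R(\alpha)=2\big(T_s\llcorner\{|p|<R\}\big)(\psi\,dp_1\wedge dp_2)+\int_{\{x_3=s,\ |\nabla f|<R\}}q(x,\nabla f).\tag{12}$$
Let $\ell(R)$ be the mass of $S_R$ over a fixed relatively compact neighbourhood of $\operatorname{spt}\psi$. Then $\int_0^\infty\ell(R)\,dR<\infty$. Hence $R\ell(R)\to0$ along some sequence $R\to\infty$.

When $\ell(R)$ is small, some slice of $S_R$ by the distance from $\operatorname{spt}\psi$ has mass less than $1$, and so vanishes. The part of $S_R$ inside that slice is a compactly supported integral cycle. By [Fe, 4.2.25], it is a sum of closed Lipschitz curves whose lengths $\ell_i$ add up to its mass.

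The coefficients of $\alpha$ are $C_\psi R^2$-Lipschitz on $\{|p|\le R\}$. A form with constant coefficients integrates to zero over a closed curve. Consequently,
$$|S_R(\alpha)|\le C_\psi R^2\sum_i\ell_i^2\le C_\psi\,(R\ell(R))^2\longrightarrow0.$$
Pass to the limit in (12) and integrate in $s$. This proves (11).

**Step 3: a Morrey estimate.** For a smooth compactly supported field $\Psi$ of symmetric matrices, define
$$(\mathcal L\Psi)_{bd}=\sum_{i,j,a,c}\epsilon_{iab}\,\epsilon_{jcd}\,\partial_a\partial_c\Psi_{ij},$$
where $\epsilon$ is the alternating symbol. The left side of (11) equals $\int\langle(\mathcal L\Psi)\nabla f,\nabla f\rangle$ for $\Psi=\psi\,e_3\otimes e_3$. By rotation invariance we may replace $e_3$ by any unit vector $e$. Six fixed matrices $e\otimes e$ span the symmetric matrices, so
$$\Big|\int\langle(\mathcal L\Psi)\nabla f,\nabla f\rangle\,dx\Big|\le C\int|\Psi|\,d\nu.\tag{13}$$

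For $z\in Q_{5/4}$ and $0<\rho<1/8$, let $w(x)=\sqrt{|x-z|^2+\rho^2}$. Then $|\nabla w|\le1$. All third derivatives in $\mathcal L(\nabla w\otimes\nabla w)$ cancel by antisymmetry, leaving
$$\mathcal L(\nabla w\otimes\nabla w)=-2\operatorname{cof}D^2w.$$
The eigenvalues of $\operatorname{cof}D^2w$ are $w^{-2}$, $\rho^2w^{-4}$ and $\rho^2w^{-4}$. They are positive everywhere and at least $1/(4\rho^2)$ on $B_\rho(z)$.

Use (13) with $\Psi=\phi\,\nabla w\otimes\nabla w$, where $\phi\in C_c^\infty(Q_2)$ equals $1$ on $Q_{3/2}$. Outside $Q_{3/2}$, the field $\mathcal L\Psi$ is bounded independently of $z$ and $\rho$. By (10),
$$\int_{B_\rho(z)}|\nabla f|^2\le C(A)\rho^2.$$
Morrey's Dirichlet growth theorem now gives (7).

**Step 4: second derivatives.** Take the continuous representative of $f$. Almost every point, which we translate to $0$, satisfies the conclusion of Lemma 2 and $\nu(Q_R)=O(R^3)$. The functions
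$$f^R(x)=R^{-2}\big(f(Rx)-P(0)-R\nabla P(0)\cdot x\big)$$
are Monge–Ampère. Their currents are the images of $T$ under the similarities $(x,p)\mapsto(x,p-\nabla P(0))/R$. The masses of these currents over $Q_4$ equal $R^{-3}\nu(Q_{4R})$, and so are bounded.

By Lemma 2, $f^R\to\frac12\langle D^2P\,x,x\rangle$ in $W^{1,1}(Q_4)$ as $R\to0$. By (7) and Arzelà–Ascoli, the convergence is uniform on $Q_1$. This is twice differentiability at $0$.

The examples in Theorem B show that the exponent $1/2$ is optimal. ∎

## 5. Proof of Theorem D

A Monge–Ampère current counts critical points with signs, so cancellation can make its mass small. Smooth approximations must still obey the Morse inequalities. We exploit this using the fact, familiar from Nisan–Szegedy [NS], that the Boolean function "not all equal" of three variables has degree two. Related bounds for topological counts in terms of Lagrangian volume or normal cycle mass appear in [CGG] and [CC].

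Work first in $\mathbb R^4$. For a large integer $N$, define
$$g_i(x)=N^{-1}\cos(2\pi Nx_i),\qquad u_N=\operatorname{median}\Big(\min_{i\le3}g_i,\ g_4,\ \max_{i\le3}g_i\Big),$$
$$\Theta(x,t)=\max\big(0,\min(1-|x|_\infty,t)\big),\qquad v_N(x)=\Theta(x,u_N(x)).$$
The $v_N$ are uniformly Lipschitz and supported in $\overline Q_1$. Let $T_0$ be the current of the zero section $\mathbb R^4\times\{0\}$.

**Lemma 4.** *The function $v_N$ is Monge–Ampère, with a current $T_N$ such that $T_N-T_0$ is supported in $\overline Q_1\times\{|p|\le C\}$ and has mass at most $CN^3$.*

*Proof.* Fix $t$ and let $y_i=\mathbf 1_{\{g_i>t\}}$. Then
$$\mathbf 1_{\{u_N>t\}}=y_1y_2y_3+y_4(y_1+y_2+y_3-y_1y_2-y_1y_3-y_2y_3).$$
Write this polynomial as $\sum_Sc_S\prod_{i\in S}y_i$. Every set $S$ that occurs has at most three elements, and $\sum_S c_S=1$.

Put $m_S=\min_{i\in S}g_i$ and $w_S=\Theta(\cdot,m_S)$. Since the identity holds for every $t$, we have $\delta_{u_N(x)}=\sum_Sc_S\delta_{m_S(x)}$ as measures on $\mathbb R$. Pushing forward by $\Theta(x,\cdot)$ gives $\delta_{v_N(x)}=\sum_Sc_S\delta_{w_S(x)}$. Two Lipschitz functions have equal gradients a.e. on the set where they agree. Hence
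$$\delta_{\nabla v_N(x)}=\sum_Sc_S\,\delta_{\nabla w_S(x)}\quad\text{for a.e. }x.\tag{14}$$
It therefore suffices to construct currents $T_S$ for the $w_S$ with the stated bounds, and to set $T_N=\sum_Sc_ST_S$.

We need a quantitative form of the result of [PR]. Let $\phi,\psi$ be smooth, convex and $K$-Lipschitz on $\mathbb R^4$, and put $B=\mathrm{Id}+D^2\phi+D^2\psi$. Then
$$D^2(\phi-\psi)=B^{1/2}YB^{1/2}\quad\text{with }\|Y\|\le1.$$
Each minor of order $d$ of this matrix is thus at most $\|\bigwedge^dB\|\le\det B$ in absolute value. The map $x\mapsto x+\nabla\phi+\nabla\psi$ is injective, so $\int_{Q_2}\det B\le C(K)$.

Now cover $\overline Q_2$ by $O(N^3)$ boxes whose sides in the directions $i\in S$ have length $1/N$. On an interval of length $2/N$ we have $\int|g_i''|\le C$ and $|g_i'|\le C$. So near each box, every $g_i$ with $i\in S$ agrees with a difference of two convex $C$-Lipschitz functions on $\mathbb R^4$. This property survives maxima and minima, with controlled constants, because
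$$\max(\phi-\psi,\tilde\phi-\tilde\psi)=\max(\phi+\tilde\psi,\tilde\phi+\psi)-(\psi+\tilde\psi).$$
Hence it holds for $w_S$.

It follows that the gradient graph of every sufficiently fine mollification of $w_S$ has mass at most $C$ over each box, and at most $CN^3$ over $Q_2$. By the Federer–Fleming compactness theorem, a subsequence of these graphs converges to an integer rectifiable cycle $T_S$. Properties 2 and 4 pass to the limit, as do the support and mass bounds. ∎

**Lemma 5.** *If $N$ is large, $h\in C^2(\overline Q_2)$ and $\|h-v_N\|_\infty<1/(10N)$, then*
$$\sum_I\int_{Q_2}|M_Ih|\ge cN^4,$$
*where $c>0$ is an absolute constant.*

*Proof.* We may assume that $h$ is smooth. Consider the $2$-cycle and the $1$-cycle
$$\Sigma=\big(\partial[0,1]^3\big)\times\{0\},\qquad\gamma=\partial\Big([\tfrac12,\tfrac32]\times\{\tfrac12\}\times\{\tfrac12\}\times[-\tfrac12,\tfrac12]\Big).$$
They have linking number $\pm1$, since $\gamma$ crosses $[0,1]^3\times\{0\}$ exactly once, transversally.

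Consider those $z\in(3\mathbb Z)^4$ for which the cube $K_z=(z+(-1,2)^4)/N$ lies in $Q_{1/2}$. There are at least $cN^4$ of them, and the cubes are disjoint. Put $\Sigma_z=(z+\Sigma)/N$ and $\gamma_z=(z+\gamma)/N$.

On $\Sigma_z$, both $g_4$ and $\max_{i\le3}g_i$ equal $1/N$. On $\gamma_z$, at least two of the three arguments of the median equal $-1/N$. Thus
$$v_N=1/N\ \text{ on }\Sigma_z,\qquad v_N=0\ \text{ on }\gamma_z.$$

Fix a smooth function $b(x)=\sum_i b_0(x_i)\ge0$ that vanishes on $Q_1$ and is at least $2$ on $\partial Q_2$. By Sard's theorem, for a.e. $p$ with $\sum|p_i|\le1/20$, the function
$$F=N(h+b-p\cdot x)$$
is Morse. It satisfies $F>N$ on $\partial Q_2$. With $\tau_z=-p\cdot z$, we have $|\tau_z|\le N/40$ and
$$F\le\tau_z+\tfrac15\ \text{ on }\gamma_z,\qquad F\ge\tau_z+\tfrac45\ \text{ on }\Sigma_z,\qquad F\le\tau_z+\tfrac65\ \text{ on }K_z.$$

Set
$$X_t=\{x\in\overline Q_2:F(x)\le t\},\qquad Z_t=\{z:\tau_z+\tfrac15<t<\tau_z+\tfrac45\}.$$
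For $z\in Z_t$, the cycle $\gamma_z$ lies in $X_t$, while $\Sigma_z$ misses $X_t$. The linking number of $\gamma_z$ with $\Sigma_{z'}$ is $\pm1$ if $z=z'$ and $0$ otherwise. So these $\gamma_z$ are linearly independent in $H_1(X_t;\mathbb Q)$. They bound in $X_{t+1}$, because $K_z\subset X_{t+1}$. Therefore
$$\dim H_2(X_{t+1},X_t;\mathbb Q)\ge\#Z_t.$$

If $Z_t\ne\emptyset$ and $N$ is large, then $X_{t+1}$ is a compact subset of $Q_2$. For a.e. $t$, the Morse inequalities thus give at least $\#Z_t$ critical points with values in $(t,t+1)$. Integrating in $t$, we see that $F$ has at least $\frac35cN^4$ critical points. The area formula, applied to $\nabla(h+b)$, now gives
$$\int_{Q_2}|\det(D^2h+D^2b)|\ge c'N^4.$$
Since $D^2b$ is diagonal and bounded, the integrand is at most $C\sum_I|M_Ih|$. ∎

*Proof of Theorem D.* Let $N$ range over the large powers of $2$, and put $\rho_N=N^{-7/8}$. Choose disjoint cubes $a_N+\rho_N\overline Q_2$ in a bounded set, and define
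$$f(x)=\sum_N\rho_N^2\,v_N\Big(\frac{x-a_N}{\rho_N}\Big).$$
This function is Lipschitz and compactly supported.

Push $T_N-T_0$ forward by the similarity $(x,p)\mapsto(a_N+\rho_Nx,\rho_Np)$. By Lemma 4, the image has mass at most
$$C\rho_N^4N^3=CN^{-1/2}.$$
These masses are summable. Adding the images to $T_0$ gives an integer rectifiable current with properties 1–4 for $f$. So $f$ is Monge–Ampère, and the support of its current is even bounded in $p$.

Suppose that $f_j\to f$ satisfies $(H_4)$. By Theorem B, the convergence is locally uniform. For each $N$, Lemma 5 therefore applies to $h(x)=\rho_N^{-2}f_j(a_N+\rho_Nx)$ once $j$ is large. It gives
$$\sum_I\int_{a_N+\rho_NQ_2}|M_If_j|\ge c\rho_N^4N^4=cN^{1/2}.$$
For large $N$, this contradicts $(H_4)$.

For $n>4$, use the function $f(x_1,\dots,x_4)$. Its current is the product of the one above with a zero section. An approximating sequence satisfying $(H_n)$ would converge locally uniformly, by Theorem B. By Fubini's theorem, its restrictions to suitably chosen parallel $4$-planes would have bounded principal minors in $L^1$ on a fixed cube containing all the cubes above. This gives the same contradiction. ∎
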